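\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}_c}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Sharp inequalities for Riesz energies]{Sharp entropy inequalities for Riesz energies via the obstacle problem for the fractional Laplacian}
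\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the Riesz energy associated with $(-\Delta)^{-s}$ in $\R^n$, where $n\geq2$ and either $0<s\leq\frac12$ or $s=1$. We prove that it satisfies a Pr\'ekopa--Leindler inequality, together with inequalities of logarithmic Sobolev and Talagrand type with sharp constants. In this range of $s$, this gives the optimal rate of convergence to the Barenblatt profile for the porous medium equation with fractional pressure, which for $s<1$ was known only in dimension one. It also shows that interaction energies with Riesz repulsion and any strictly convex attraction have a unique minimizer up to translations.

The main tool is a comparison principle for three solutions of the obstacle problem. Its proof combines a mountain pass argument with the fact that global solutions are classically subharmonic away from the contact set.
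\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The porous medium equation with fractional pressure}

Let $n\geq2$ and $s\in(0,1]$, and set
\[
\gamma:=n-2s,\qquad
g(r):=\begin{cases} r^{-\gamma}&\text{if }\gamma>0,\\ -\log r&\text{if }\gamma=0.\end{cases}
\]
We write $\Pc$ for the set of compactly supported probability measures on $\R^n$. The potential and the energy of $\mu\in\Pc$ are
\[
u^\mu(x):=\int g(|x-\xi|)\,d\mu(\xi),\qquad \I(\mu):=\frac12\int u^\mu\,d\mu .
\]
Thus $u^\mu$ is a positive multiple of $(-\Delta)^{-s}\mu$.

The equation
\begin{equation}\label{pme}
\partial_t\rho=\divv\bigl(\rho\,\nabla u^\rho\bigr)\qquad\text{in }\R^n\times(0,\infty)
\end{equation}
was proposed by Caffarelli and V\'azquez \cite{CV1} to describe a gas in a porous medium whose pressure is a nonlocal function of the density. For $s=1$ it is a mean field model for vortices in superconductors. To study large times one sets
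\begin{equation}\label{rescale}
\widehat\rho(x,t):=L(t)^n\rho\bigl(L(t)x,t\bigr),\qquad L(t):=\bigl(1+(n+2-2s)t\bigr)^{\frac1{n+2-2s}} .
\end{equation}
In the time variable $\log L$, the density $\widehat\rho$ is a gradient flow of
\[
\E_V(\mu):=\I(\mu)+\int V\,d\mu
\]
with $V(x)=\frac12|x|^2$. This energy, often called the entropy of the flow, is dissipated at the rate
\[
\mathcal D_V(\rho):=\int\bigl|\nabla u^\rho+\nabla V\bigr|^2\,d\rho .
\]

\subsection{Equilibrium measures and the obstacle problem}

For a continuous confining field $V$, the functional $\E_V$ has a unique minimizer $\mu_V$, the equilibrium measure. Its potential $u=u^{\mu_V}$ solves the obstacle problem
\begin{equation}\label{obstacle}
\min\bigl\{u-\varphi,\ (-\Delta)^su\bigr\}=0\quad\text{in }\R^n,\qquad \varphi:=c(V)-V,
\end{equation}
for a suitable constant $c(V)$. When $V=\frac12|x|^2$, the minimizer is the Barenblatt profile $\mu_*=c\,(R^2-|x|^2)_+^{1-s}$; see \cite{CV2,BIK}.

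The question we address is whether the dissipation $\mathcal D_V(\rho)$ controls the excess energy $\E_V(\rho)-\E_V(\mu_V)$. Such a bound is the counterpart for $\I$ of the logarithmic Sobolev inequality, and it is what one needs to quantify the convergence of $\widehat\rho$ to $\mu_*$.

\subsection{Known results}
What is known depends strongly on the dimension.
\smallskip

$\bullet$ {\bf The one-dimensional case.}
On the line, $\I$ is displacement convex in the sense of McCann \cite{Mc}. For the logarithmic kernel, the sharp logarithmic Sobolev and Talagrand inequalities are part of free probability \cite{BV,Bi,HPU}, and Ledoux \cite{Le} proved an inequality of Pr\'ekopa--Leindler type. For Riesz kernels, Carrillo, Huang, Santos, and V\'azquez \cite{CHSV} obtained the corresponding entropy inequalities and deduced the exponential convergence of $\widehat\rho$. They left the case $n\geq2$ open.
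\smallskip

$\bullet$ {\bf Higher dimensions.}
For $n\geq2$ displacement convexity fails (see Remark \ref{rem:geodesic}). Caffarelli and V\'azquez \cite{CV2} proved that $\widehat\rho\to\mu_*$ by a compactness argument. To our knowledge, no rate was available for general data when $s<1$. For $s=1$, Bertozzi, Laurent, and L\'eger \cite{BLL} obtained rates in $L^1$ from the explicit evolution of the density along trajectories. Also for $s=1$, Chafa\"i, Hardy, and Ma\"ida \cite{CHM} showed that the excess energy controls a multiple of the squared Wasserstein distance $W_1^2$.

There are also Brunn--Minkowski inequalities for the minimal energy of a set, that is, for capacity. For convex bodies they are due to Borell \cite{Bo} when $s=1$ and to Novaga and Ruffini \cite{NR} when $s=\frac12$. General compact sets were recently treated by Akman \cite{Ak} for variational capacities and by Clark and Laugesen \cite{CL} for $s<\frac12$. These results involve no external field.
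\smallskip

$\bullet$ {\bf Interaction energies.}
The same lack of convexity is the obstruction in the uniqueness problem for minimizers of
\begin{equation}\label{J}
\mathcal J_W(\mu):=\frac12\iint\bigl(g(|x-x'|)+W(x-x')\bigr)\,d\mu(x)\,d\mu(x'),
\end{equation}
where $W$ is an attractive potential. The link with \eqref{obstacle} was exploited in \cite{CDM}. For $W(x)=|x|^\alpha$, uniqueness and radial symmetry hold when $2\leq\alpha\leq4$, by a convexity argument of Lopes \cite{Lo}. Shu \cite{Sh2} extended this to $\alpha$ slightly outside $[2,4]$. For $s=1$, the steady states supported on a ball were studied in \cite{FHK,FH}, where numerical experiments suggest that they attract all solutions, and perturbations of a quadratic $W$ were treated in \cite{ShT}. For general radial kernels, minimizers need not be radial \cite{Sh1}.

\subsection{Statement of the results}

From now on we assume that
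\begin{equation}\label{range}
n\geq2,\qquad\text{and either}\quad 0<s\leq\tfrac12\quad\text{or}\quad s=1 .
\end{equation}
Our method does not cover $\frac12<s<1$; the reason is explained in Remark \ref{rem:range}. Under \eqref{range}, we answer the question above with the best constant. We denote by $W_2$ the quadratic Wasserstein distance.

\begin{thm}\label{thm:LSI}
Let $V\in C^1(\R^n)$ be such that $V-\frac\kappa2|x|^2$ is convex for some $\kappa>0$. Then every $\rho\in\Pc$ satisfies
\begin{equation}\label{T2}
\frac\kappa2\,W_2(\rho,\mu_V)^2\leq \E_V(\rho)-\E_V(\mu_V).
\end{equation}
If moreover $\rho$ has a bounded density and $\nabla u^\rho\in L^2_{\rm loc}(\R^n)$, then
\begin{equation}\label{LSI}
\E_V(\rho)-\E_V(\mu_V)\leq\frac1{2\kappa}\,\mathcal D_V(\rho).
\end{equation}
When $V=\frac\kappa2|x|^2$, the translates of $\mu_V$ give equality in both inequalities.
\end{thm}

By a \emph{weak solution} of \eqref{pme} we mean a weakly continuous curve $[0,\infty)\ni t\mapsto\rho(t)\in\Pc$ which solves the equation in distributions and has the following properties for every $T>0$: in $\R^n\times[0,T]$ the density $\rho$ is bounded and has bounded support, and $\nabla u^\rho\in L^2(B_T\times(0,T))$. Such a solution exists for every bounded initial density in $\Pc$. For $s\leq\frac12$ this is proved in \cite{CV1}, where the gradient bound follows from the estimate $\rho\in L^2((0,T);H^{1-s})$. For $s=1$ see \cite{BLL}.

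\begin{thm}\label{thm:rate}
Let $\rho$ be any weak solution of \eqref{pme}, let $\widehat\rho$ be given by \eqref{rescale}, and set $\mathcal H:=\E_V-\E_V(\mu_*)$ with $V=\frac12|x|^2$. Then, for all $t\geq0$,
\begin{equation}\label{rate}
\mathcal H\bigl(\widehat\rho(t)\bigr)\leq \bigl(1+(n+2-2s)t\bigr)^{-\frac2{n+2-2s}}\,\mathcal H\bigl(\rho(0)\bigr).
\end{equation}
Consequently
\[
W_2\bigl(\widehat\rho(t),\mu_*\bigr)+\bigl\|\widehat\rho(t)-\mu_*\bigr\|_{\dot H^{-s}}\leq C_{n,s}\,\mathcal H\bigl(\rho(0)\bigr)^{1/2}\,(1+t)^{-\frac1{n+2-2s}} .
\]
Equality holds in \eqref{rate} for the spatial translates of the self-similar solution starting from~$\mu_*$.
\end{thm}

Our next result concerns \eqref{J}. It applies in particular to $W(x)=|x|^\alpha$ for all $\alpha>1$.

\begin{thm}\label{thm:unique}
Let $W:\R^n\to\R$ be even and strictly convex. Then $\mathcal J_W$ has a minimizer among probability measures, and it is unique up to translations. If $W$ is radial, the minimizer is radial about its barycenter and its support is a closed ball.
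\end{thm}

All three theorems follow from a Pr\'ekopa--Leindler inequality, in which no convexity is assumed. We call $V:\R^n\to\R\cup\{+\infty\}$ \emph{admissible} if it is lower semicontinuous and $V(x)\geq c|x|-C$ for some $c,C>0$. We denote by $\F(V)$ the infimum of $\E_V$ over probability measures.

\begin{thm}\label{thm:PL}
Let $\lambda_0,\lambda_1>0$ with $\lambda_0+\lambda_1=1$.
\begin{itemize}
\item[(A)] If $V,V_0,V_1$ are admissible and
\begin{equation}\label{hypPL}
V(\lambda_0x_0+\lambda_1x_1)\leq\lambda_0V_0(x_0)+\lambda_1V_1(x_1)\qquad\forall\,x_0,x_1\in\R^n,
\end{equation}
then $\F(V)\leq\lambda_0\F(V_0)+\lambda_1\F(V_1)$.
\item[(B)] Any $\mu_0,\mu_1\in\Pc$ admit a coupling $\pi$ whose image $\nu$ under $(x_0,x_1)\mapsto\lambda_0x_0+\lambda_1x_1$ satisfies
\[
\I(\nu)\leq\lambda_0\I(\mu_0)+\lambda_1\I(\mu_1).
\]
\end{itemize}
\end{thm}

For fields taking only the values $0$ and $+\infty$, part (A) is the Brunn--Minkowski inequality for Riesz capacity. Part (B) replaces displacement convexity. The coupling may depend on the weights and need not be optimal, but this does not matter in the applications.
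\smallskip

Our starting point is an idea of Barrios, Figalli, and Ros-Oton \cite[Section 3]{BFR}. They noticed that a global solution of \eqref{obstacle} is subharmonic in the ordinary sense outside its contact set, and that its extension to $\R^n\times(0,\infty)$ decreases in the extra variable. These signs let them apply local maximum principles to a nonlocal problem, and so prove nondegeneracy at the free boundary. We use the same information to control the Morse index of the function
\[
\Phi(X_0,X_1)=\lambda_0u_0(X_0)+\lambda_1u_1(X_1)-u(\lambda_0X_0+\lambda_1X_1),
\]
built from the extensions of three solutions.

Maximum principles for functions of two points go back to Gabriel \cite{Ga}. Here, however, the supremum of $\Phi$ carries no information, since one can send one point to infinity and keep the other on its contact set. We look instead at the mountain pass between the two ways of doing so. At a pass, the Hessian of $\Phi$ has at most one positive eigenvalue. Away from the contact sets, the monotonicity of the extension forces it to have two, after a small perturbation. The linear algebra in this step is a variant of the one behind the theorems of Lewy \cite{Lw} and Gleason and Wolff \cite{GW} on Hessians of harmonic functions, which were applied to the half-Laplacian in \cite{Ku,LS}. The outcome is an inequality between the constants $c(V)$ in \eqref{obstacle}, and Theorem~\ref{thm:PL}(A) follows by integration.

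The remaining steps adapt known arguments for the Boltzmann entropy. See \cite{LCCV} for the duality between (A) and (B), \cite{BL,OV} for the passage to functional inequalities, and \cite{Mc} for uniqueness.
\smallskip

Section~\ref{sec:prel} collects the facts on potentials that we need. Section~\ref{sec:crit} contains two finite-dimensional lemmas, which we use in Section~\ref{sec:three} to prove the comparison principle. Theorem~\ref{thm:PL} is proved in Section~\ref{sec:PL}, Theorems~\ref{thm:LSI} and~\ref{thm:rate} in Section~\ref{sec:LSI}, and Theorem~\ref{thm:unique} in Section~\ref{sec:unique}.

\section{Preliminaries}\label{sec:prel}

\subsection{Equilibrium measures}
For an admissible $V$ and an arbitrary probability measure $\mu$, the energy is understood as
\begin{equation}\label{double}
\E_V(\mu)=\frac12\iint\bigl(g(|x-x'|)+V(x)+V(x')\bigr)\,d\mu(x)\,d\mu(x').
\end{equation}
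The integrand is lower semicontinuous and bounded below by $c(|x|+|x'|)-C$. Hence $\E_V$ is weakly lower semicontinuous and its sublevel sets are tight.

If $\mu,\nu\in\Pc$ have finite energy, then
\begin{equation}\label{posdef}
\I(\nu)-\I(\mu)-\int u^\mu\,d(\nu-\mu)=\I(\nu-\mu)=c_{n,s}\|\nu-\mu\|_{\dot H^{-s}}^2\geq0;
\end{equation}
see \cite[Chapter I]{La}. In particular $\I$ is convex on $\Pc$.

In order to treat both cases in \eqref{range} at once, we set
\[
(N,a):=\begin{cases}(n+1,\,1-2s)&\text{if }s\leq\frac12,\\ (n,\,0)&\text{if }s=1.\end{cases}
\]
Then $a\geq0$ and $N-1+a=\gamma+1$. The last coordinate of $X\in\R^N$ is denoted by $y$. When $s\leq\frac12$ we identify $\R^n$ with $\{y=0\}$, and we extend potentials to $\R^N$ by
\[
u^\mu(X):=\int g(|X-\xi|)\,d\mu(\xi).
\]
This is the extension of \cite{CS}.

\begin{lem}\label{lem:frostman}
Let $V:\R^n\to\R$ be continuous and admissible. Then $\E_V$ has a unique minimizer $\mu_V$, and $\mu_V\in\Pc$. Its potential is continuous in $\R^N$, and
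\begin{equation}\label{frostman}
u^{\mu_V}+V\geq c(V)\quad\text{in }\R^n,\qquad u^{\mu_V}+V=c(V)\quad\text{on }\supp\mu_V,
\end{equation}
where $c(V):=2\I(\mu_V)+\int V\,d\mu_V$.
\end{lem}

\begin{proof}
Frostman's theorem (see \cite[Theorem I.1.3]{ST} and \cite[Chapter 2]{Se}) gives a unique minimizer, which has compact support. It also gives the inequality in \eqref{frostman} outside a set of capacity zero, hence Lebesgue almost everywhere, and the equality $\mu_V$-almost everywhere.

Write $u=u^{\mu_V}$. At every $x\in\R^n$ with $u(x)<\infty$, the averages of $u$ on $B_r(x)$ tend to $u(x)$ as $r\downarrow0$. If $\gamma=0$ this holds by superharmonicity. If $\gamma>0$ it holds by dominated convergence, because the average of $|\cdot-\xi|^{-\gamma}$ on $B_r(x)$ is at most $C|x-\xi|^{-\gamma}$. So the inequality in \eqref{frostman} holds everywhere. By lower semicontinuity, $u+V\leq c(V)$ on $\supp\mu_V$, and \eqref{frostman} follows.

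In particular, the restriction of $u$ to $\supp\mu_V$ is finite and continuous. By the continuity principle for Riesz and logarithmic potentials (\cite[Theorem 1.7]{La}, \cite[Theorem II.3.5]{ST}), applied in $\R^N$, this implies that $u$ is continuous in the whole space.
\end{proof}

The minimal energy can be recovered from the constants $c(\beta V)$. Formulas of this kind, with the mass as the parameter, appear in \cite{BR}.

\begin{lem}\label{lem:integral}
If $V:\R^n\to\R$ is continuous and admissible, then
\[
\F(V)=\int_1^\infty c(\beta V)\,\frac{d\beta}{\beta^3}.
\]
\end{lem}

\begin{proof}
The function $f(\beta):=\F(\beta V)$ is finite on $(0,\infty)$, and
\[
f(\beta')\leq f(\beta)+(\beta'-\beta)\int V\,d\mu_{\beta V}\qquad\forall\,\beta,\beta'>0 .
\]
So $f$ is concave, and $f'(\beta)=\int V\,d\mu_{\beta V}\geq\min V$ for almost every $\beta$. It follows that $f'$ is bounded on $[1,\infty)$, and thus $\beta^{-2}f(\beta)\to0$ as $\beta\to\infty$. Moreover
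\[
c(\beta V)=2f(\beta)-\beta f'(\beta)=-\beta^3\bigl(\beta^{-2}f(\beta)\bigr)'
\]
almost everywhere, and it remains to integrate.
\end{proof}

\subsection{Regularized potentials and their monotonicity}
Consider the operator
\[
\LL:=\Delta+\frac ay\,\partial_y ,
\]
where $\Delta$ is the Laplacian of $\R^N$. We use it in $\{y>0\}$ if $s\leq\frac12$. If $s=1$ we use it in all of $\R^N$, and every term containing the factor $a$ is understood to be zero.

Fix a smooth nondecreasing function $\vartheta$ with $\vartheta=0$ on $[0,\frac12]$ and $\vartheta=1$ on $[1,\infty)$. For $\eps\in(0,1)$ define $g_\eps$ by
\[
g_\eps'(r)=\vartheta(r/\eps)\,g'(r),\qquad g_\eps=g\quad\text{on }[\eps,\infty),
\]
and let $u^\mu_\eps(X):=\int g_\eps(|X-\xi|)\,d\mu(\xi)$. This is a smooth function in $\R^N$.

\begin{lem}\label{lem:reg}
Let $\mu\in\Pc$ be supported in $B_\ell$, with $\ell\geq1$.
\begin{itemize}
\item[(a)] $\LL u^\mu_\eps\leq0$, with equality wherever $\dist(X,\supp\mu)\geq\eps$.
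\item[(b)] If $s\leq\frac12$, then $u^\mu_\eps$ is even in $y$, and $\partial_yu^\mu_\eps\leq0$ in $\{y>0\}$.
\item[(c)] $u^\mu_\eps(X)\geq g(|X|+\ell)$ for all $X$, and $u^\mu_\eps(X)\leq g(|X|-\ell)$ for $|X|>\ell$.
\item[(d)] If $u^\mu$ is finite and continuous in $\R^N$, then $u^\mu_\eps\to u^\mu$ locally uniformly as $\eps\downarrow0$.
\end{itemize}
\end{lem}

\begin{proof}
For $\xi\in\R^n$ and $r=|X-\xi|$, the identity $N-1+a=\gamma+1$ gives
\[
\LL\bigl[g_\eps(|X-\xi|)\bigr]=r^{-\gamma-1}\bigl(r^{\gamma+1}g_\eps'(r)\bigr)'.
\]
Since $r^{\gamma+1}g'(r)$ is a negative constant, (a) follows. Items (b) and (c) hold because $g_\eps$ is nonincreasing, $g_\eps\leq g$, and $g_\eps=g$ on $[1,\infty)$. Finally $g_\eps\uparrow g$ as $\eps\downarrow0$, so (d) follows from Dini's theorem.
\end{proof}

Item (b) is the monotonicity used in \cite{BFR}. Together with (a) and $a\geq0$, it gives $\Delta u^\mu_\eps\geq0$ away from the support of $\mu$.

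\section{Two lemmas on critical points}\label{sec:crit}

The first lemma turns information on Laplacians into information on the Morse index. It is essential that the off-diagonal block is symmetric.

\begin{lem}\label{lem:algebra}
Let $A,B,C$ be real symmetric $N\times N$ matrices, and set
\[
H:=\begin{pmatrix}A&B\\ B&C\end{pmatrix},\qquad
T:=\begin{pmatrix}\tr A&\tr B\\ \tr B&\tr C\end{pmatrix}.
\]
If $T$ is positive definite, then $H$ has at least two positive eigenvalues, counted with multiplicity.
\end{lem}

\begin{proof}
For an invertible $2\times2$ matrix $M$, the matrix $(M\otimes{\rm Id})^{\top}H(M\otimes{\rm Id})$ has the same signature as $H$. Its blocks are symmetric, and their traces form the matrix $M^{\top}TM$. We may therefore assume that
\[
\tr A>0,\qquad \tr B=0,\qquad \tr C>0 .
\]

Suppose that $H$ has at most one positive eigenvalue. All these properties survive if we subtract from $H$ a small positive multiple of the identity, so we may also assume that $C$ is invertible. Then $C$ has exactly one positive eigenvalue. After the same orthogonal change of basis in both copies of $\R^N$,
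\[
C={\rm diag}(d_1,-d_2,\dots,-d_N),\qquad d_j>0,\qquad d_1>d_2+\dots+d_N .
\]
The matrix $H$ is congruent to ${\rm diag}(A-BC^{-1}B,\,C)$, so $A-BC^{-1}B\leq0$. Taking the trace,
\begin{equation}\label{trace}
0<\tr A\leq\sum_{k=1}^N\frac{B_{1k}^2}{d_1}-\sum_{j=2}^N\sum_{k=1}^N\frac{B_{jk}^2}{d_j}.
\end{equation}
Now $B_{1k}^2/d_1\leq B_{k1}^2/d_k$ for $k\geq2$. Also, since $\tr B=0$, the Cauchy--Schwarz inequality gives
\[
B_{11}^2=\Bigl(\sum_{j\geq2}B_{jj}\Bigr)^2\leq d_1\sum_{j\geq2}\frac{B_{jj}^2}{d_j}.
\]
So the right hand side of \eqref{trace} is nonpositive, a contradiction.
\end{proof}

The second lemma is the mountain pass argument.

\begin{lem}\label{lem:pass}
Let $\OO$ be an open subset of a Euclidean space, and let $\Phi\in C^\infty(\OO)$ be a Morse function such that all the sets $\{\Phi\geq t\}$ are compact. Let $\A_0,\A_1$ be relatively closed subsets of $\OO$, and let $t_0\in\R$. Assume that every point $P$ with $\Phi(P)\geq t_0$ has the following properties.
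\begin{itemize}
\item[(i)] $P\notin\A_0\cap\A_1$.
\item[(ii)] If $P\notin\A_0\cup\A_1$ and $\nabla\Phi(P)=0$, then $D^2\Phi(P)$ has at least two positive eigenvalues.
\item[(iii)] If $P\in\A_j$ is not an interior point of $\A_j$, there is a vector $e$ such that $P+\tau e\in\A_j$ for all small $|\tau|$, and either $\partial_e\Phi(P)\neq0$ or $\partial_{ee}\Phi(P)>0$.
\end{itemize}
Then no connected subset of $\{\Phi\geq t_0\}$ meets both $\A_0$ and $\A_1$.
\end{lem}

\begin{proof}
Assume the contrary, and let $t\geq t_0$ be the supremum of the levels $t'$ such that some component of $\{\Phi\geq t'\}$ meets both sets. A Hausdorff limit of compact connected sets is connected, so some component of $\{\Phi\geq t\}$ meets both sets as well.

Let $G$ be a component of the open set $\{\Phi>t\}$. It cannot meet both $\A_0$ and $\A_1$, since the minimum of $\Phi$ on a path in $G$ joining them would exceed $t$. On the other hand $G$ contains a local maximum point of $\Phi$, which lies in $\A_0\cup\A_1$ by (ii). Hence $\{\Phi>t\}$ is the disjoint union of $G_0$ and $G_1$, where $G_j$ is the union of the components meeting $\A_j$. Define the compact sets
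\[
F_j:=\overline{G_j}\cup\bigl(\A_j\cap\{\Phi\geq t\}\bigr),\qquad j=0,1 .
\]
A point of $\{\Phi\geq t\}$ outside $\overline{G_0}\cup\overline{G_1}$ is a local maximum point, so it belongs to $\A_0\cup\A_1$. Thus $\{\Phi\geq t\}=F_0\cup F_1$. By the first paragraph, there exists $P\in F_0\cap F_1$. Since $F_j\cap\{\Phi>t\}=G_j$, we have $\Phi(P)=t$.

By the implicit function theorem or the Morse lemma, $P$ has arbitrarily small neighborhoods $\mathcal N$ such that $\mathcal N^+:=\mathcal N\cap\{\Phi>t\}$ is connected or empty, with one exception. If $P$ is a critical point with exactly one positive eigenvalue, then $\mathcal N^+$ has two components. In that case $\Phi-t=\xi_1^2-|\xi'|^2$ in a Morse chart. So any segment centered at $P$, in a direction $e$ with $\partial_{ee}\Phi(P)>0$, meets both components.

If $P\notin\A_0\cup\A_1$, then $P\in\overline{G_0}\cap\overline{G_1}$, so $\mathcal N^+$ meets both $G_0$ and $G_1$. But (ii) excludes the exceptional case, so $\mathcal N^+$ is connected. This is a contradiction.

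Otherwise we may suppose that $P\in\A_0$. Then $P\notin\A_1$ by (i), so $P\in\overline{G_1}$. However, every component of $\mathcal N^+$ meets $\A_0$. This is clear for small $\mathcal N$ if $P$ is interior to $\A_0$. If it is not, the segment given by (iii) meets $\mathcal N^+$; in the exceptional case we must have $\partial_{ee}\Phi(P)>0$, so it meets both components. Therefore $\mathcal N^+\subset G_0$, which contradicts $P\in\overline{G_1}$.
\end{proof}

\section{A three-point comparison principle}\label{sec:three}

This section is the core of the paper.

\begin{prop}\label{prop:three}
Let $\lambda_0,\lambda_1>0$ with $\lambda_0+\lambda_1=1$, and let $\mu,\mu_0,\mu_1\in\Pc$ have potentials that are finite and continuous in $\R^N$. Then there exist $x_0\in\supp\mu_0$ and $x_1\in\supp\mu_1$ such that
\[
u^\mu(\lambda_0x_0+\lambda_1x_1)\leq\lambda_0u^{\mu_0}(x_0)+\lambda_1u^{\mu_1}(x_1).
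\]
\end{prop}

\begin{proof}
Set $S_i:=\supp\mu_i$. The statement is unchanged if we translate each $\mu_i$ by a vector $b_i\in\R^n$, and $\mu$ by $\lambda_0b_0+\lambda_1b_1$. So we assume that $0\in S_0\cap S_1$, and we fix $\ell\geq1$ such that the three supports lie in $B_\ell$. Balls of $\R^N$ centered at the origin are denoted by $\BB_R$. Given $X_0,X_1\in\R^N$, we write $y_0,y_1$ for their last coordinates and
\[
Z:=\lambda_0X_0+\lambda_1X_1 .
\]
We suppose that the conclusion fails, and construct a function that contradicts Lemma~\ref{lem:pass}.
\medskip

\noindent\emph{Step 1: a path joining the two supports.}
Let
\[
K_i:=\{X\in\R^N:\dist(X,S_i)\leq\eps\},\qquad v_i:=u^{\mu_i}_\eps,\qquad v:=u^\mu_\eps,
\]
and for $\theta\in(0,1)$ define
\[
\Psi(X_0,X_1):=\lambda_0v_0(X_0)+\lambda_1v_1(X_1)-\theta\,v(Z).
\]
By compactness and Lemma \ref{lem:reg}(d), we can fix $\delta>0$ and $\eps\in(0,1)$ such that
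\begin{equation}\label{low1}
\Psi\leq-2\delta\qquad\text{on }K_0\times K_1
\end{equation}
for all $\theta$ sufficiently close to $1$.

For $r>\ell$ consider the segment
\[
\Gamma:=\bigl\{(r_0e_N,r_1e_N)\,:\,r_0,r_1\geq\eps,\ \lambda_0r_0+\lambda_1r_1=r\bigr\}.
\]
Since $0\in S_0\cap S_1$, we have $X_0\in K_0$ at one of its ends and $X_1\in K_1$ at the other. By Lemma \ref{lem:reg}(c) and the convexity of $g$,
\begin{equation}\label{high}
\Psi\geq t_1:=g(r+\ell)-\theta\,g(r-\ell)\qquad\text{on }\Gamma .
\end{equation}
If $\gamma>0$, we fix $\theta$ so that \eqref{low1} holds, and then $r$ so large that $t_1>0$. If $\gamma=0$, we fix $r$ so large that $g(r+\ell)-g(r-\ell)>-\delta$, and then $\theta$ so close to $1$ that \eqref{low1} holds and $t_1>-\delta$.

Using Lemma \ref{lem:reg}(c) again, for $R>\ell$ we get
\begin{equation}\label{low2}
\Psi\leq g(R-\ell)-\theta\,g(2R+\ell)\qquad\text{if }R\leq|X_0|,|X_1|\leq2R .
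\end{equation}
As $R\to\infty$ the right hand side tends to $0$ if $\gamma>0$, and to $-\infty$ if $\gamma=0$. We fix $R$ so large that it is smaller than $t_1$, that $K_0\cup K_1\subset\BB_R$, and that $\Gamma\subset\BB_R\times\BB_R$.

Let $D:=\BB_{2R}\cap\{y>0\}$ if $s\leq\frac12$, and $D:=\BB_{2R}$ if $s=1$. The open set $\OO:=D\times D$ contains $\Gamma$, and $Z\in D$ for all points of $\OO$. Define
\begin{align*}
\A_0&:=\{(X_0,X_1)\in\OO\,:\,X_0\in K_0\ \text{ or }\ |X_1|\geq R\},\\
\A_1&:=\{(X_0,X_1)\in\OO\,:\,X_1\in K_1\ \text{ or }\ |X_0|\geq R\}.
\end{align*}
Then $\Gamma$ meets both sets. A point of $\A_0\cap\A_1$ either lies in $K_0\times K_1$ or satisfies $|X_0|,|X_1|\geq R$. Hence \eqref{low1}--\eqref{low2} provide a number $t_0$ such that
\begin{equation}\label{gap}
\sup_{\A_0\cap\A_1}\Psi<t_0<\min_\Gamma\Psi .
\end{equation}

\noindent\emph{Step 2: penalization.}
For $X\in D$ set
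\[
U_i(X):=v_i(X)+\eta\bigl(|X|^2+y\bigr)-\chi_1(|X|)-\chi_2(y),\qquad U(X):=\theta\,v(X),
\]
and on $\OO$ define
\[
\Phi(X_0,X_1):=\lambda_0U_0(X_0)+\lambda_1U_1(X_1)-U(Z).
\]
Here $\eta>0$ is so small that the terms containing it do not affect \eqref{gap}. The function $\chi_1\geq0$ is smooth on $[0,2R)$, vanishes on $[0,\frac32R]$, and tends to $+\infty$ at $2R$.

If $s=1$ we take $\chi_2\equiv0$. If $s\leq\frac12$, then $|\partial_yv_i|\leq Cy$ in $D$, because $v_i$ is smooth and even in $y$. We choose $h\in(0,\eps)$ with $Ch<\eta$, and a smooth nonincreasing function $\chi_2$ on $(0,\infty)$ which vanishes on $[h,\infty)$ and tends to $+\infty$ at $0$. In this way, when $s\leq\frac12$,
\begin{equation}\label{strip}
\partial_yU_i>0\qquad\text{in }\{X\in D:\ |X|\leq R,\ y\leq h\}.
\end{equation}

The superlevel sets of $\Phi$ are compact subsets of $\OO$. Also, \eqref{gap} holds with $\Phi$ in place of $\Psi$, since $\chi_1$ and $\chi_2$ are nonnegative and vanish along $\Gamma$.
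\medskip

\noindent\emph{Step 3: the Hessian of $\Phi$.}
Let
\[
D_i:=\{X\in D\,:\,|X|\leq R,\ \dist(X,S_i)\geq\eps\}.
\]
Fix $(X_0,X_1)\in\OO$ and put $q:=-\partial_yU(Z)$. By Lemma \ref{lem:reg}(b) and \eqref{range},
\begin{equation}\label{sign}
aq\geq0,
\end{equation}
and by Lemma \ref{lem:reg}(a),
\begin{equation}\label{lapU}
\Delta U(Z)\leq\frac{aq}{\lambda_0y_0+\lambda_1y_1}.
\end{equation}

Call the index $i$ \emph{free} at this point if $X_i\in D_i$ and $\nabla_{X_i}\Phi=0$. For a free index we have $\nabla U_i(X_i)=\nabla U(Z)$. If $s\leq\frac12$ this gives $\partial_yU_i(X_i)=-q\leq0$, so $y_i>h$ by \eqref{strip}. Thus in all cases $\chi_1$ and $\chi_2$ vanish near $X_i$, and Lemma \ref{lem:reg}(a) yields
\[
\LL U_i(X_i)=\eta\Bigl(2N+2a+\frac a{y_i}\Bigr)>0 .
\]
In other words,
\begin{equation}\label{lapUi}
\Delta U_i(X_i)>\frac{aq}{y_i}\qquad\text{if $i$ is free.}
\end{equation}

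The four $N\times N$ blocks of $D^2\Phi$ are symmetric, the off-diagonal ones being equal to $-\lambda_0\lambda_1D^2U(Z)$. The matrix of their traces defines the quadratic form
\[
T(\sigma)=\lambda_0\sigma_0^2\,\Delta U_0(X_0)+\lambda_1\sigma_1^2\,\Delta U_1(X_1)-(\lambda_0\sigma_0+\lambda_1\sigma_1)^2\Delta U(Z),\qquad\sigma\in\R^2 .
\]
Let $\sigma\neq0$ be such that $\sigma_i=0$ whenever $i$ is not free. By \eqref{sign}--\eqref{lapUi} and the Cauchy--Schwarz inequality,
\begin{equation}\label{key}
T(\sigma)>aq\left(\frac{\lambda_0\sigma_0^2}{y_0}+\frac{\lambda_1\sigma_1^2}{y_1}-\frac{(\lambda_0\sigma_0+\lambda_1\sigma_1)^2}{\lambda_0y_0+\lambda_1y_1}\right)\geq0 .
\end{equation}
When both indices are free we can apply Lemma \ref{lem:algebra}. When $i$ is free we can take for $\sigma$ the corresponding coordinate vector. We conclude that:
\begin{itemize}
\item[(P1)] at every point of $D_0\times D_1$, either $\nabla\Phi\neq0$ or $D^2\Phi$ has at least two positive eigenvalues;
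\item[(P2)] at every point of $\OO$ with $X_i\in D_i$, either $\nabla_{X_i}\Phi\neq0$ or $\Delta_{X_i}\Phi>0$.
\end{itemize}
\medskip

\noindent\emph{Step 4: conclusion.}
Properties (P1) and (P2) are open conditions on the derivatives of $\Phi$, and they hold on relatively closed subsets of $\OO$. So they remain true on the compact set $\{\Phi\geq t_0-1\}$ if we add to $\Phi$ a small linear function. As $\OO$ is bounded, such a perturbation preserves \eqref{gap} and the compactness of the superlevel sets, and the new superlevel set at height $t_0$ lies in the old one at height $t_0-1$. By Sard's theorem we may therefore assume that $\Phi$ is a Morse function, with (P1) and (P2) valid on $\{\Phi\geq t_0\}$.

We check the hypotheses of Lemma \ref{lem:pass} at a point $P=(X_0,X_1)$ with $\Phi(P)\geq t_0$. Condition (i) follows from \eqref{gap}. Condition (ii) follows from (P1), because $\OO\setminus(\A_0\cup\A_1)\subset D_0\times D_1$.

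For (iii), by symmetry let $P$ be a point of $\A_0$ which is not interior to it. Then $|X_1|\leq R$. Since $P\notin\A_1$, we also have $X_1\notin K_1$ and $|X_0|<R$. There are two cases.
\begin{itemize}
\item[-] If $X_0\in K_0$, then $\{X_0\}\times D\subset\A_0$ and $X_1\in D_1$. We take $i=1$.
\item[-] If $X_0\notin K_0$, then $|X_1|=R$, so $D\times\{X_1\}\subset\A_0$ and $X_0\in D_0$. We take $i=0$.
\end{itemize}
In both cases (P2) provides a coordinate direction $e$ in the variable $X_i$ with $\partial_e\Phi(P)\neq0$ or $\partial_{ee}\Phi(P)>0$. This proves (iii).

Lemma \ref{lem:pass} now says that no connected subset of $\{\Phi\geq t_0\}$ meets both $\A_0$ and $\A_1$. By \eqref{gap} the segment $\Gamma$ is such a subset, and this contradiction ends the proof.
\end{proof}

\begin{rem}\label{rem:range}
For $\frac12<s<1$ the extension is still decreasing in $y$, but $a=1-2s$ is negative. The middle term in \eqref{key} then has the wrong sign, and we have not been able to compensate for it. The proofs in the remaining sections use \eqref{range} only through Proposition~\ref{prop:three}.
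\end{rem}

\section{The Pr\'ekopa--Leindler inequality}\label{sec:PL}

In this section $z$ stands for $\lambda_0x_0+\lambda_1x_1$.

\begin{proof}[Proof of Theorem \ref{thm:PL}(A)]
Assume first that the three fields are finite and continuous. By Lemma~\ref{lem:frostman} we can apply Proposition \ref{prop:three} to $\mu=\mu_V$ and $\mu_i=\mu_{V_i}$. At the resulting points $x_i\in\supp\mu_i$, \eqref{frostman} and \eqref{hypPL} give
\[
c(V)\leq u^\mu(z)+V(z)\leq\sum_{i=0,1}\lambda_i\bigl(u^{\mu_i}(x_i)+V_i(x_i)\bigr)=\lambda_0c(V_0)+\lambda_1c(V_1).
\]
The same holds for $\beta V,\beta V_0,\beta V_1$, for every $\beta\geq1$. The claim follows from Lemma \ref{lem:integral}.

In the general case we may assume that $m:=\lambda_0\F(V_0)+\lambda_1\F(V_1)$ is finite, so that none of the three fields is identically $+\infty$. Define
\[
V^k(x):=\inf_{\xi\in\R^n}\bigl\{V(\xi)+k|x-\xi|\bigr\},
\]
and define $V_i^k$ in the same way. For large $k$ these functions are Lipschitz and admissible, and they increase to $V$ and $V_i$. By the triangle inequality they satisfy \eqref{hypPL}. So the first part of the proof gives $\F(V^k)\leq m$.

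For $k\geq j$ we then have $\E_{V^j}(\mu_{V^k})\leq m$. By the remarks after \eqref{double}, a subsequence of $\mu_{V^k}$ converges weakly to a probability measure $\mu$, and $\E_{V^j}(\mu)\leq m$ for all large $j$. By monotone convergence, $\F(V)\leq\E_V(\mu)\leq m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PL}(B)]
We may assume that $m:=\lambda_0\I(\mu_0)+\lambda_1\I(\mu_1)$ is finite. Let $S_i:=\supp\mu_i$ and $S:=\lambda_0S_0+\lambda_1S_1$. A continuous function on one of these compact sets becomes admissible when extended by $+\infty$, and we make this extension tacitly. Let $\Pi$ be the set of couplings of $\mu_0$ and $\mu_1$, which is convex and weakly compact.

Let $V\in C(S)$ and $V_i\in C(S_i)$ satisfy \eqref{hypPL}. By part (A),
\[
\F(V)\leq\lambda_0\E_{V_0}(\mu_0)+\lambda_1\E_{V_1}(\mu_1)=m+\lambda_0\int V_0\,d\mu_0+\lambda_1\int V_1\,d\mu_1 .
\]
By the Kantorovich duality \cite[Theorem 1.3]{Vi}, for fixed $V$ the infimum of the sum of the last two terms over all such $V_0,V_1$ equals $\max_{\pi\in\Pi}\int V(z)\,d\pi$. Hence
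\begin{equation}\label{dual}
\min_{\pi\in\Pi}\Bigl(\F(V)-\int V(z)\,d\pi\Bigr)\leq m\qquad\forall\,V\in C(S).
\end{equation}
In particular $\F$ is finite on $C(S)$.

The energy $\I$ is convex and weakly lower semicontinuous on the probability measures $\nu$ on $S$. So the Fenchel--Moreau theorem gives
\[
\I(\nu)=\sup_{V\in C(S)}\Bigl(\F(V)-\int V\,d\nu\Bigr).
\]
The expression in brackets in \eqref{dual} is affine and continuous in $\pi$, and concave and continuous in $V$. By the minimax theorem,
\[
\min_{\pi\in\Pi}\I(z_\#\pi)=\sup_{V\in C(S)}\ \min_{\pi\in\Pi}\Bigl(\F(V)-\int V(z)\,d\pi\Bigr)\leq m .\qedhere
\]
\end{proof}

\begin{rem}\label{rem:geodesic}
In general the optimal coupling does not have this property. Let $\sigma$ be a smooth radial probability density supported in $B_{1/10}$, and let
\[
\mu_t:=\tfrac12\bigl(\sigma(\cdot-b_t)+\sigma(\cdot+b_t)\bigr),\qquad b_t:=e_1+te_2 .
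\]
For $|t|$ small this is a Wasserstein geodesic. The two bumps are closest when $t=0$, so $\I(\mu_t)$ has a strict maximum there.
\end{rem}

\section{Entropy inequalities and proof of Theorems \ref{thm:LSI} and \ref{thm:rate}}\label{sec:LSI}

\begin{proof}[Proof of Theorem \ref{thm:LSI}]
We may assume that $\I(\rho)<\infty$. For $\lambda\in(0,1)$, apply Theorem~\ref{thm:PL}(B) with $\mu_0=\rho$, $\mu_1=\mu_V$, and weights $(1-\lambda,\lambda)$. We obtain a coupling $\pi$ and a measure $\nu$, both depending on $\lambda$, such that
\begin{equation}\label{conv}
\I(\nu)\leq(1-\lambda)\I(\rho)+\lambda\I(\mu_V).
\end{equation}

By \eqref{conv}, the minimality of $\mu_V$, and the uniform convexity of $V$,
\[
\E_V(\mu_V)\leq\E_V(\nu)\leq(1-\lambda)\E_V(\rho)+\lambda\E_V(\mu_V)-\frac\kappa2\lambda(1-\lambda)\int|x_1-x_0|^2\,d\pi .
\]
The last integral is at least $W_2(\rho,\mu_V)^2$. Rearranging, dividing by $1-\lambda$, and letting $\lambda\uparrow1$, we get \eqref{T2}.

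For \eqref{LSI}, suppose first that $\rho\in C_c^\infty(\R^n)$, so that $u:=u^\rho$ is smooth in $\R^n$. By \eqref{conv}, \eqref{posdef}, and Taylor's formula,
\begin{align*}
\lambda\bigl(\I(\mu_V)-\I(\rho)\bigr)\geq\I(\nu)-\I(\rho)
&\geq\int\Bigl(u\bigl(x_0+\lambda(x_1-x_0)\bigr)-u(x_0)\Bigr)\,d\pi\\
&\geq\lambda\int\nabla u(x_0)\cdot(x_1-x_0)\,d\pi-C\lambda^2 .
\end{align*}
The constant $C$ is independent of $\lambda$, since $\pi$ is concentrated on $\supp\rho\times\supp\mu_V$. We divide by $\lambda$ and add the integral with respect to $\pi$ of
\[
V(x_1)-V(x_0)\geq\nabla V(x_0)\cdot(x_1-x_0)+\frac\kappa2|x_1-x_0|^2 .
\]
This gives
\begin{align*}
\E_V(\mu_V)-\E_V(\rho)&\geq\int\Bigl((\nabla u+\nabla V)(x_0)\cdot(x_1-x_0)+\frac\kappa2|x_1-x_0|^2\Bigr)\,d\pi-C\lambda\\
&\geq-\frac1{2\kappa}\,\mathcal D_V(\rho)-C\lambda,
\end{align*}
and \eqref{LSI} follows as $\lambda\downarrow0$.

For a general $\rho$, let $\rho_\eps:=\rho*\zeta_\eps$, where $\zeta_\eps$ is a standard even mollifier. These densities are uniformly bounded, are supported in a fixed ball, and converge to $\rho$ almost everywhere. Hence $\E_V(\rho_\eps)\to\E_V(\rho)$. Moreover $\nabla u^{\rho_\eps}=\zeta_\eps*\nabla u^\rho\to\nabla u^\rho$ in $L^2_{\rm loc}$, so $\mathcal D_V(\rho_\eps)\to\mathcal D_V(\rho)$. Thus \eqref{LSI} passes to the limit.

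Finally, let $V=\frac\kappa2|x|^2$ and $\rho=\mu_V(\cdot-b)$. The measure $\mu_V$ is a dilate of $\mu_*$, so its barycenter is the origin and $\E_V(\rho)-\E_V(\mu_V)=\frac\kappa2|b|^2$. Also $W_2(\rho,\mu_V)=|b|$, and \eqref{frostman} gives $\nabla u^\rho+\nabla V=\kappa b$ in the interior of $\supp\rho$. So equality holds in \eqref{T2} and \eqref{LSI}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Let $\tau:=\log L(t)$ and $w(\cdot,\tau):=\widehat\rho(\cdot,t)$. Since $L'/L=L^{-\gamma-2}$, a change of variables in \eqref{pme} gives
\[
\partial_\tau w=\divv J,\qquad J:=w\,(\nabla u^w+x).
\]
On bounded time intervals, $J$ has bounded support and is square integrable in space and time.

We first show that the energy identity holds. Let $w_\eps:=w*\zeta_\eps$, the convolution being in space. Then $\partial_\tau w_\eps=\divv(J*\zeta_\eps)$, so $\tau\mapsto w_\eps(\tau)$ is locally absolutely continuous with values in $L^2$, and its support is locally bounded in time. Since $\zeta_\eps*x=x$, we obtain
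\[
\E_V\bigl(w_\eps(\tau)\bigr)-\E_V\bigl(w_\eps(0)\bigr)=-\int_0^\tau\!\!\int_{\R^n}J\cdot\bigl(\zeta_\eps*\zeta_\eps*\nabla u^w+x\bigr)\,dx\,d\tau' .
\]
By weak continuity, $w(\tau)$ is a bounded density for every $\tau$, so the left hand side converges as $\eps\downarrow0$. The right hand side converges because $\nabla u^w$ is locally square integrable. Therefore
\[
\mathcal H\bigl(w(\tau)\bigr)=\mathcal H\bigl(w(0)\bigr)-\int_0^\tau\mathcal D_V\bigl(w(\tau')\bigr)\,d\tau'\qquad\forall\,\tau\geq0 .
\]

For almost every $\tau$ we can apply \eqref{LSI} to $w(\tau)$, with $\kappa=1$. Thus $\frac d{d\tau}\mathcal H(w)\leq-2\mathcal H(w)$ almost everywhere, and
\[
\mathcal H\bigl(w(\tau)\bigr)\leq e^{-2\tau}\mathcal H\bigl(w(0)\bigr),
\]
which is \eqref{rate}. The bound for $W_2$ follows from \eqref{T2}. The bound in $\dot H^{-s}$ follows from \eqref{posdef} and \eqref{frostman}, which give
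\[
\mathcal H(w)=\I(w-\mu_*)+\int\bigl(u^{\mu_*}+V\bigr)\,d(w-\mu_*)\geq c_{n,s}\|w-\mu_*\|_{\dot H^{-s}}^2 .
\]
Finally, for the solution $\rho(x,t)=L^{-n}\mu_*\bigl((x-b)/L\bigr)$ we have $\widehat\rho=\mu_*(\cdot-b/L)$ and $\mathcal H(\widehat\rho)=\frac12|b|^2L^{-2}$. So \eqref{rate} is an equality.
\end{proof}

\section{Uniqueness of minimizers and proof of Theorem \ref{thm:unique}}\label{sec:unique}

We begin with a standard fact, whose short proof we include.

\begin{lem}\label{lem:exist}
Let $W$ be even and strictly convex. Then $\mathcal J_W$ has a minimizer among probability measures, and every minimizer has compact support.
\end{lem}

\begin{proof}
The function $W$ has a strict minimum at the origin, so it grows at least linearly. Hence $k(x):=g(|x|)+W(x)$ is lower semicontinuous and satisfies $k(x)\geq c|x|-C$. A measure $\mu$ with $\mathcal J_W(\mu)<\infty$ thus has a finite first moment. After a translation its barycenter is the origin, and Jensen's inequality gives
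\begin{equation}\label{jensen}
(k*\mu)(x)\geq c|x|-C\qquad\forall\,x\in\R^n .
\end{equation}
Integrating \eqref{jensen} with respect to $\mu$, we see that centered minimizing sequences are tight. A minimizer then exists by lower semicontinuity.

Let $\mu$ be a centered minimizer. Comparing it with $(1+tf)\mu$, where $f$ is bounded and $\int f\,d\mu=0$, we find that $k*\mu$ is $\mu$-almost everywhere equal to a finite constant. By \eqref{jensen}, $\mu$ has compact support.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Let $\mu_0,\mu_1$ be minimizers. By Lemma \ref{lem:exist} we can apply Theorem~\ref{thm:PL}(B) with $\lambda_0=\lambda_1=\frac12$; let $\pi$ and $\nu$ be as there. Then
\begin{align*}
0&\leq\mathcal J_W(\nu)-\frac{\mathcal J_W(\mu_0)+\mathcal J_W(\mu_1)}2\\
&\leq\frac12\iint\left[W\Bigl(\frac{(x_0-x_0')+(x_1-x_1')}2\Bigr)-\frac{W(x_0-x_0')+W(x_1-x_1')}2\right]d\pi(x_0,x_1)\,d\pi(x_0',x_1').
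\end{align*}
By strict convexity the integrand is negative unless $x_1-x_0=x_1'-x_0'$. So this equality holds $\pi\otimes\pi$-almost everywhere, which means that $x_1-x_0$ is $\pi$-almost everywhere constant. Hence $\mu_1$ is a translate of $\mu_0$.

Let now $W$ be radial, and let $\mu$ be the minimizer with barycenter at the origin. By uniqueness it is invariant under rotations. To describe its support, set $V:=W*\mu$, which is finite, strictly convex, and admissible. The right derivative of $t\mapsto\mathcal J_W\bigl((1-t)\mu+t\mu_V\bigr)$ at $t=0$ is nonnegative. With \eqref{posdef}, this gives
\[
0\leq\int(u^\mu+V)\,d(\mu_V-\mu)\leq\E_V(\mu_V)-\E_V(\mu).
\]
So $\mu=\mu_V$, and Lemma \ref{lem:frostman} applies to $\mu$.

Suppose that $\R^n\setminus\supp\mu$ has a bounded component $G$. In $G$ we have the subharmonicity noticed in \cite{BFR}, which here reads
\[
\Delta_xu^\mu(x)=\gamma(2-2s)\int\frac{d\mu(\xi)}{|x-\xi|^{\gamma+2}}\geq0 .
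\]
Thus $u^\mu+V$ is subharmonic in $G$. It is continuous, at least $c(V)$ in $G$, and equal to $c(V)$ on $\partial G$, so it is constant in $G$. Then $V$ is both convex and superharmonic in $G$, hence affine there, which is impossible.

Therefore $\supp\mu$ is a compact radial set whose complement has no bounded component. It is not a single point, because $\I(\mu)<\infty$. Hence it is a closed ball.
\end{proof}

\end{document}
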